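# On the moduli space of principally polarized abelian varieties of dimension 5 and periods of K3 surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal A_g$ be the moduli space of complex principally polarized abelian varieties of dimension $g$, and let $\mathcal A_g(2)$ be its covering by level two structures. Let $\mathcal X_g$ be the universal family, that is, the coarse moduli space of pairs $(A,a)$ with $a\in A$. It is the boundary divisor of Mumford's partial compactification $\mathcal A'_{g+1}$, ([M1]).

The Kodaira dimension of $\mathcal A_g$ is now known for all $g$. This space is unirational for $g\le5$, ([C], [D1]), and of general type for $g\ge7$, ([M1]). It has Kodaira dimension zero for $g=6$, ([DSS], [W]). Verra proved that $\mathcal X_4$ is unirational, ([V]), and Farkas and Verra did the same for $\mathcal X_5$, ([FV]).

These unirationality proofs construct varieties which dominate the moduli space. One would like to describe the moduli space itself. For curves of genus 6 such a description is due to Artebani and Kondō: $\mathcal M_6$ is birational to a period space of K3 surfaces, ([AK]). Since K3 surfaces are also a main tool of [V], we consider the following problem:

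*Are $\mathcal A_5$ and $\mathcal X_4$ birational to moduli spaces of Hodge structures of K3 type?*

By superrigidity $\mathcal A_5$ carries no polarized integral variation of K3 type with non constant period map. Nevertheless the answer is positive. Consider the lattice of signature $(2,15)$
$$N=U^2\oplus D_4^3\oplus A_1$$
and its period domain $\Omega(N)$. The group $O(N)$ acts on the symplectic space $N/2N^*\cong\mathbf F_2^{10}$. We denote the kernel of this action by $\Gamma$.

**Theorem.**

*(1) $\mathcal A_5$ is birational to $O(N)\backslash\Omega(N)$. The 27 Prym curves over a general point correspond to the 27 even overlattices of $N$ of index two.*

*(2) This map lifts to an $Sp_{10}(\mathbf F_2)$-equivariant birational map between $\mathcal A_5(2)$ and $\Gamma\backslash\Omega(N)$.*

*(3) It sends $\mathcal X_4$, and also the thetanull divisor of $\mathcal A_5$, birationally onto Heegner divisors. Hence each of them is birational to an arithmetic quotient of the type IV domain of dimension 14.*

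The variety $\mathcal A_5(2)$ is of general type. So (2) is a birational map between irreducible locally symmetric varieties of general type whose domains have ranks 5 and 2. We know of no earlier example of general type with different domains, both of rank at least two. We also obtain the following results.

- There is an orthogonal modular variety of dimension 14 and Kodaira dimension 10.
- Two very general Prym curves of genus 6 have the same Prym variety if and only if their twisted K3 surfaces are Fourier–Mukai partners.
- The Schottky–Jung map in genus 5 factors through a map of degree 119 between orthogonal modular varieties.

The theorem does not decide whether $\mathcal A_5$ is rational.

Here is a summary of the proof. For $a=3,5,7,9$ let $\mathcal F_a$ be the modular variety of the even lattice of signature $(2,15)$ with discriminant group $(\mathbf Z/2)^a$. The lattice $N$ is the case $a=7$. Inclusions of index two define correspondences $\mathcal{RF}_a$ between $\mathcal F_a$ and $\mathcal F_{a+2}$. We identify the following two rows, term by term:
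$$
\begin{array}{ccccccccc}
\mathcal T&\longleftarrow&\mathcal H&\xrightarrow{\ 5\ }&\mathcal M_6&\longleftarrow&\mathcal R_6&\xrightarrow{\ 27\ }&\mathcal A_5\\[2pt]
\mathcal F_3&\longleftarrow&\mathcal{RF}_3&\xrightarrow{\ 5\ }&\mathcal F_5&\longleftarrow&\mathcal{RF}_5&\xrightarrow{\ 27\ }&\mathcal F_7
\end{array}
$$
Here $\mathcal T$ parametrizes trigonal curves of genus 7, $\mathcal H$ parametrizes curves of genus 6 with a $g^1_4$, and $\mathcal R_6$ is the Prym moduli space.

The middle column is the theorem of [AK]. In section 4 we move to the left. A $g^1_4$ gives a genus one fibration on the K3 surface, and we show that its Jacobian fibration depends only on the associated trigonal curve. In section 5 a monodromy argument matches the points of order two in the two rows. In section 6 we move to the right. Two tetragonally related Prym curves give two sublattices of the same lattice with $a=3$, and their intersection is the period point of the common Prym variety.

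Besides [AK], two earlier ideas should be mentioned. Van Geemen related the trigonal construction to Brauer classes on elliptic K3 surfaces, ([vG]). Ma used trigonal curves, and finite correspondences between the modular varieties of 2-elementary lattices, to study moduli of K3 surfaces with an involution, ([Ma1], [Ma2]).

## 2. Preliminaries on Pryms and notations

A point of $\mathcal R_g$ is a pair $(C,\eta)$, where $C$ has genus $g$ and $\eta\in J(C)[2]$ is non zero. Its Prym variety is denoted by $P(C,\eta)$. We use four classical results.

**(P1)** There is a natural isomorphism $P(C,\eta)[2]=\eta^\perp/\langle\eta\rangle$, where the orthogonal is taken for the Weil pairing, ([M2]).

**(P2)** The Prym map $P:\mathcal R_6\to\mathcal A_5$ is generically finite of degree 27, ([DS]).

**(P3)** *The trigonal construction,* ([R], [D2] 2.4). Let $f:C\to\mathbf P^1$ be a general point of the irreducible variety $\mathcal H$. The partitions of the fibres of $f$ into two pairs form a smooth trigonal curve $B$ of genus 7. The pairs themselves form an étale double cover of $B$, given by some $\alpha\in J(B)[2]$. One has $J(C)\cong P(B,\alpha)$, and $(C,f)\mapsto(B,\alpha)$ is birational onto the space of all such pairs with $\alpha\ne0$. In particular $\mathcal H\dashrightarrow\mathcal T$ has degree $2^{14}-1$.

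**(P4)** *The tetragonal construction,* ([D2] 2.5). Let $\tilde C_1\to C_1\to\mathbf P^1$ be a connected étale double cover of a simply branched cover of degree four. Its monodromy lies in $W(D_4)$, acting on the weights of the vector representation, and the local monodromies are reflections. The actions on the weights of the two half-spin representations define two more towers $\tilde C_i\to C_i\to\mathbf P^1$ of the same kind, $i=2,3$. The three Prym varieties are isomorphic as principally polarized abelian varieties.

We freely replace moduli spaces by dense Zariski open subsets, so that generically finite maps become étale coverings. Two elementary lemmas will be used repeatedly.

**Lemma 2.1.** *Let $f:Z\dashrightarrow Z_1$ and $g:Z\dashrightarrow Z_2$ be dominant maps of irreducible varieties, with $f$ generically finite. If $g$ is constant on a very general fibre of $f$, then $g=h\circ f$ for a rational map $h$. If moreover $g$ is generically finite and $\deg g=\deg f$, then $h$ is birational.*

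*Proof.* The image of $(f,g)$ has degree one over $Z_1$, so it is the graph of a rational map. Degrees are multiplicative. ∎

A local system $V$ of symplectic $\mathbf F_2$-spaces is called *full* if its monodromy group is $Sp(V)$. For $x\in V$ let $t_x$ be the transvection $y\mapsto y+(y,x)x$.

**Lemma 2.2.** *Let $V,V'$ be symplectic local systems over $\mathbf F_2$, of the same rank $\ge6$, on a smooth irreducible variety $Z$. Assume that $V$ is full.*

*(1) Every isomorphism of coverings $\varphi:V-\{0\}\to V'-\{0\}$ is linear and symplectic.*

*(2) Let $Z'\to Z$ be a connected finite covering whose monodromy group has order less than $|Sp(V)|$. Then every isomorphism $V\cong V'$ over $Z'$ descends to $Z$.*

*Proof.* (1) The two monodromy groups act faithfully on isomorphic coverings, so they have the same order. Hence $V'$ is full.

The subgroup fixing two distinct non zero vectors $x,y$ contains $t_z$ for every $z\in\{x,y\}^\perp$. Therefore its non zero fixed vectors are exactly $x,y,x+y$. The same holds in $V'$, so $\varphi(x+y)=\varphi(x)+\varphi(y)$.

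Now $\varphi t_x\varphi^{-1}$ is symplectic, and its difference with the identity has image $\langle\varphi(x)\rangle$. So it equals $t_{\varphi(x)}$, and $\varphi$ preserves the pairing.

(2) On the Galois closure of $Z'\to Z$ the monodromy group of $V$ is a non trivial normal subgroup of the simple group $Sp(V)$. So $V$ is still full there, and has no automorphism other than the identity. Hence the isomorphism is unique on the Galois closure, and therefore Galois invariant. ∎

*Some frequent notations:*

- $U$ is the hyperbolic plane and $L^*$ is the dual of a lattice $L$. Root lattices are negative definite.
- If $L$ has signature $(2,n)$, then $\Omega(L)=\{[\omega]\in\mathbf P(L\otimes\mathbf C):\omega^2=0,\ (\omega,\bar\omega)>0\}$. It consists of two copies of the type IV domain of dimension $n$.
- *Very general* means outside a countable union of proper closed subvarieties.

## 3. Some useful lattices of rank 17

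An even lattice $L$ is *2-elementary* if $2L^*\subset L$. For $a=3,5,7,9$ we say that $L$ has *type $a$* if it is even, of signature $(2,15)$, and $L^*/L\cong(\mathbf Z/2)^a$.

By Nikulin's theorems, ([N] 3.6.2 and 3.6.3), an indefinite even 2-elementary lattice with $a$ odd is determined by $a$ and its signature. Moreover $O(L)$ surjects onto the orthogonal group of the discriminant form. So the lattices of types $3,5,7,9$ are respectively
$$
U^2\oplus E_8\oplus D_4\oplus A_1,\qquad U^2\oplus D_8\oplus D_4\oplus A_1,\qquad N,\qquad U\oplus U(2)\oplus D_4^3\oplus A_1 .
$$

**Definition 3.1.** For $L$ of type $a$ we put
$$
V(L)=L/2L^*,\qquad Q(L)=\{x\in L^*/L\ :\ x^2\in\mathbf Z\}.
$$

The space $V(L)$ has dimension $17-a$ over $\mathbf F_2$, and $(x,y)\bmod2$ is a non degenerate alternating form on it.

The space $Q(L)$ carries the quadratic form $x^2\bmod2$. In the list above each $D_4$ contributes an anisotropic plane, while $D_8$ and $U(2)$ contribute a hyperbolic plane. So $Q(L)$ is non degenerate, of dimension $a-1$ and Arf invariant one. It is an orthogonal summand of index two in $L^*/L$, hence $O(L)$ surjects onto $O(Q(L))$. We obtain the following table.

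| $a$ | 3 | 5 | 7 | 9 |
|---|---|---|---|---|
| $\dim V(L)$ | 14 | 12 | 10 | 8 |
| non zero isotropic vectors of $Q(L)$ | 0 | 5 | 27 | 119 |
| $O(Q(L))$ | $S_3$ | $S_5$ | $W(E_6)$ | $O_8^-(\mathbf F_2)$ |

The non zero isotropic vectors correspond to the even overlattices of index two. An even overlattice of a 2-elementary lattice is 2-elementary, so these have type $a-2$.

**Lemma 3.2.** *The map $O(L)\to Sp(V(L))$ is surjective.*

*Proof.* Let $u,u'$ be the standard basis of a summand $U$. Let $\rho$ generate the summand $A_1$, so that $\rho\in2L^*$.

Assume first that $e\in V(L)$ satisfies $(e,u')=1$. Then $e$ has a representative $x$ with $(x,u')=1$. Adding $\rho$ changes $x^2$ by $2$ modulo $4$, and adding $2u'$ changes it by $4$. So we can assume $x^2=-2$, and the reflection in $x$ induces $t_e$.

If $e\neq0$ and $(e,u')=0$, choose $e'$ with $(e',u')=(e',e)=1$. Then $t_e=t_{e'}t_{e+e'}t_{e'}$ is also in the image. Transvections generate the symplectic group. ∎

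For a non zero $e\in V(L)$ we define the sublattice of index two
$$
L^e=\{x\in L\ :\ (x,e)\equiv0 \bmod 2\}.
$$

**Lemma 3.3.** *The lattices $L^e$ are exactly the 2-elementary sublattices of index two in $L$. Moreover $V(L^e)=e^\perp/\langle e\rangle$.*

*Proof.* A sublattice $L'$ of index two is defined by a condition $(x,y)\in2\mathbf Z$, with $y\in L^*-2L^*$. Its dual is $L^*+\mathbf Z\,y/2$.

If $L'$ is 2-elementary then $y\in L'\subset L$. Conversely, if $y\in L$ then $2L'^*=2L^*+\mathbf Zy$ is contained in $L'$, because $y^2$ is even. This formula for $2L'^*$ also gives the last statement. ∎

Two distinct non zero isotropic vectors of $Q(L)$ are called *incident* if their sum is isotropic.

**Lemma 3.4.** *Let $L'$ have type $a+4$, where $a=3$ or $5$.*

*(1) The incidence graph on the non zero isotropic vectors of $Q(L')$ is connected.*

*(2) Let $u_1,u_2$ be incident, and let $L_1,L_2$ be the corresponding overlattices. Then $L=L_1+L_2$ has type $a$. There are distinct, non zero, orthogonal $e_1,e_2\in V(L)$ such that*
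$$
L_i=L^{e_i},\qquad L'=(L_1)^{\bar e_2}=(L_2)^{\bar e_1},
$$
*where $\bar e_j$ is the class of $e_j$ in $V(L_i)=e_i^\perp/\langle e_i\rangle$.*

*Proof.* (1) Two distinct vertices which are not incident span a hyperbolic plane. Its orthogonal complement has dimension at least 4, so it contains a non zero isotropic vector. This vector is incident to both.

(2) The subgroup $\langle u_1,u_2\rangle$ is isotropic, so $L$ is even of type $a$. By Lemma 3.3 we have $L_i=L^{e_i}$ with $e_1\ne e_2$, and $L'=L_1\cap L_2$. A representative of $e_2$ lies in $2L_2^*\subset2L'^*\subset L'\subset L_1$. Hence $(e_1,e_2)=0$, and the formula for $L'$ follows. ∎

**Definition 3.5.** A *Hodge lattice of type $a$* is a lattice $L$ of type $a$ together with a point of $\Omega(L)$. Their moduli space is $\mathcal F_a=O(L)\backslash\Omega(L)$. The moduli space of pairs $(L,e)$, where $L$ is such a Hodge lattice and $e\in V(L)$ is non zero, is $\mathcal{RF}_a$.

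These are normal quasi-projective varieties of dimension 15. Consider the isometry which is $-1$ on a summand $U$ and $+1$ on its complement. It exchanges the components of $\Omega(L)$ and acts trivially on $V(L)$ and $Q(L)$. Together with Lemma 3.2, this shows that $\mathcal F_a$, $\mathcal{RF}_a$ and $\Gamma\backslash\Omega(N)$ are irreducible.

A general Hodge lattice has only the automorphisms $\pm1$, which act trivially on $V(L)$ and $Q(L)$. So these spaces form local systems on an open subset of $\mathcal F_a$. Their monodromy groups are $Sp(V(L))$ and $O(Q(L))$.

**Proposition 3.6.** *The forgetful map $\mathcal{RF}_a\to\mathcal F_a$ is finite of degree $2^{17-a}-1$. For $a=3,5,7$ the map*
$$
s_a:\mathcal{RF}_a\to\mathcal F_{a+2},\qquad (L,e)\mapsto L^e,
$$
*is finite, of degree $5$, $27$, $119$ and with monodromy group $S_5$, $W(E_6)$, $O_8^-(\mathbf F_2)$ respectively.*

*Proof.* We have $\mathcal{RF}_a=(O(L)\cap O(L^e))\backslash\Omega(L)$, and both maps come from inclusions of finite index.

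The general fibre of the first map is $V(L)-\{0\}$. By Lemma 3.3 the fibre of $s_a$ at a general $L'$ is the set of its even overlattices of index two. This is the set of non zero isotropic vectors of $Q(L')$. They span $Q(L')$, so the statement follows from the table. ∎

## 4. K3 surfaces and curves of genus 6

Let $\Sigma\subset\mathbf P^5$ be the smooth quintic Del Pezzo surface. A general canonical curve of genus 6 is an element $C\in|-2K_\Sigma|$, uniquely up to $\operatorname{Aut}\Sigma=S_5$. Its five $g^1_4$'s are cut by the five pencils of conics of $\Sigma$, (see [AK]). Let
$$
p:X\to\Sigma
$$
be the double cover branched along $C$. It is a K3 surface, and $S=p^*\operatorname{Pic}\Sigma$ is a primitive sublattice of $H^2(X,\mathbf Z)$, isometric to $\langle2\rangle\oplus A_1^4$. So
$$
T(C):=S^\perp
$$
is a Hodge lattice of type 5.

**Theorem 4.1** ([AK]). *The map $C\mapsto T(C)$ is a birational map $\mathcal M_6\dashrightarrow\mathcal F_5$.*

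In particular $T(C)$ is the transcendental lattice of $X$ when $C$ is very general.

We use the letter $f$ both for a pencil of conics and for the $g^1_4$ which it cuts. Put $F=p^*f$. The five classes $F/2\in S^*/S$ are distinct, non zero and isotropic.

Since $H^2(X,\mathbf Z)$ is unimodular, there is $t\in T(C)$, unique modulo $2T(C)$, such that $(t+F)/2$ is integral. Then $t/2$ is a non zero isotropic vector of $Q(T(C))$, and
$$
T(C,f):=T(C)+\mathbf Z\,t/2
$$
is a Hodge lattice of type 3. By Lemma 3.3 we have $T(C)=T(C,f)^{e_f}$ for a unique $e_f$.

**Proposition 4.2.** *The map $(C,f)\mapsto(T(C,f),e_f)$ is a birational map $\mathcal H\dashrightarrow\mathcal{RF}_3$.*

*Proof.* The five pencils give the five non zero isotropic vectors of $Q(T(C))$. So we have a bijection between the fibre of $\mathcal H\to\mathcal M_6$ at $C$ and the fibre of $s_3$ at $T(C)$. It is locally constant in $C$. By Theorem 4.1 it is an isomorphism of finite coverings of a Zariski open set, hence it is algebraic. ∎

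The next proposition is the geometric step of the proof.

**Proposition 4.3.** *Let $(C,f)\in\mathcal H$ be very general and let $B$ be its trigonal curve. Then the Hodge lattice $T(C,f)$ depends only on $B$.*

*Proof.* The pencil $|F|$ is a fibration $X\to\mathbf P^1$ in curves of genus one. Let $J$ be the K3 surface birational to its relative $\operatorname{Pic}^2$. We show that $T(C,f)$ is the transcendental lattice of $J$, and then that $B$ determines $J$.

*(1) The transcendental lattice of $J$.* The Mukai vector $v=(0,F,2)$ is primitive and isotropic. For a $v$-generic polarization, the moduli space of stable sheaves on $X$ with vector $v$ is a K3 surface. Its second cohomology is Hodge isometric to $v^\perp/\mathbf Zv$, ([Mk], see also [H] chapters 10 and 11). Line bundles of degree two on the smooth members of $|F|$ form an open subset of it. So this surface is $J$.

Let $l$ be the pull-back of a line of $\Sigma$ which is a section of $f$. Then $(l,F)=2$, so $v=\exp(l)\cdot(0,F,0)$. Multiplication by $\exp(l)$ is a Hodge isometry of the Mukai lattice. Therefore
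$$
H^2(J,\mathbf Z)\cong U\oplus F^\perp/\mathbf ZF,
$$
where $F^\perp\subset H^2(X,\mathbf Z)$ and the summand $U$ is algebraic.

The transcendental lattice of $J$ is thus the saturation of $T(C)$ in $F^\perp/\mathbf ZF$. It contains the class of $(t+F)/2$, so it contains $T(C,f)$. By the table a lattice of type 3 has no proper even overlattice. Hence the two lattices are equal.

*(2) An equation for $J$.* The pencil $f$ is the pencil of conics through four points of a plane. This embeds $\Sigma$ in $\mathbf P^1\times\mathbf P^2$ as a divisor of bidegree $(1,2)$, with $-K_\Sigma=\mathcal O_\Sigma(1,1)$. Since $H^1(\mathbf P^1\times\mathbf P^2,\mathcal O(1,0))=0$, the curve $C$ is cut on $\Sigma$ by a form of bidegree $(2,2)$. So $X$ has equations
$$
{}^tx\,m_1(\lambda,\mu)\,x=0,\qquad w^2={}^tx\,m_2(\lambda,\mu)\,x,
$$
where $m_i$ is a symmetric $3\times3$ matrix of binary forms of degree $i$.

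The generic fibre of $X$ is therefore the base locus of a pencil of quadrics in $\mathbf P^3$. A line bundle of degree two on it is the same as a ruling of a quadric of the pencil. Hence its $\operatorname{Pic}^2$ is the discriminant double cover of the pencil. It follows that $J$ is birational to the double plane
$$
y^2=\Delta(\lambda,\mu,\nu),\qquad \Delta:=\det\big(\nu\,m_1(\lambda,\mu)+m_2(\lambda,\mu)\big).
$$
We have $\Delta=d_3\nu^3+d_4\nu^2+d_5\nu+d_6$, where $d_i$ is a binary form of degree $i$. The form $d_3=\det m_1$ is non zero. It has no common root with $d_6=\det m_2$, because $m_2$ is general. So $\Delta=0$ is a sextic with a triple point at $o=(0:0:1)$, and it contains no line through $o$.

*(3) The curve $B$ determines the sextic.* On a general line through $o$, the three remaining points of the sextic are the three singular conics through a fibre of $f:C\to\mathbf P^1$. These are the partitions of that fibre into two pairs. So the sextic is birational to $B$, and the projection from $o$ is the $g^1_3$.

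Let $Y$ be the blow-up of the plane at $o$. The strict transform of the sextic has arithmetic genus $10-3=7$. Hence it is smooth and equal to $B$.

The adjoint system $|K_Y+B|$ consists of the cubics double at $o$. It embeds $Y$ in $\mathbf P^6$ as a scroll and cuts the complete canonical system on $B$. So $Y$ is the union of the lines spanned by the divisors of the unique $g^1_3$ of the canonical curve $B$.

Therefore $B$ determines the pair $(Y,B)$. Contracting the unique $(-1)$-curve of $Y$ we recover the plane sextic, and hence $J$. ∎

We will write $T(B)$ for the Hodge lattice $T(C,f)$.

## 5. Points of order two

**Proposition 5.1.** *The map $B\mapsto T(B)$ is a birational map $\mathcal T\dashrightarrow\mathcal F_3$. There is an isomorphism of full symplectic local systems*
$$
\kappa_B:J(B)[2]\to V(T(B))
$$
*such that $T(C)=T(B)^{\kappa_B(\alpha)}$ whenever $(C,f)$ corresponds to $(B,\alpha)$ under (P3).*

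*Proof.* By Propositions 3.6 and 4.2, the map $\mathcal H\dashrightarrow\mathcal F_3$ has degree $2^{14}-1$. By Proposition 4.3 it is constant on a very general fibre of $\mathcal H\dashrightarrow\mathcal T$, which has the same degree. Lemma 2.1 gives the first statement.

Over an open subset of $\mathcal T\sim\mathcal F_3$, the covering $\mathcal H$ now has two descriptions. It is $J(B)[2]-\{0\}$ by (P3), and it is $V(T(B))-\{0\}$ by Proposition 4.2. Let $\kappa_B$ be the resulting bijection, and apply Lemma 2.2 (1). ∎

Let $(C,f)$ correspond to $(B,\alpha)$, and put $e=\kappa_B(\alpha)$. By (P1), (P3) and Lemma 3.3 we obtain an isomorphism
$$
\kappa_C:\ J(C)[2]=\alpha^\perp/\langle\alpha\rangle\ \xrightarrow{\ \kappa_B\ }\ e^\perp/\langle e\rangle=V(T(C)).
$$

**Proposition 5.2.** *The isomorphism $\kappa_C$ is symplectic and does not depend on $f$. The map $(C,\eta)\mapsto(T(C),\kappa_C(\eta))$ is a birational map $\mathcal R_6\dashrightarrow\mathcal{RF}_5$.*

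*Proof.* The local system $V(T(C))$ on an open subset of $\mathcal M_6\sim\mathcal F_5$ is full of rank 12. The covering $\mathcal H\to\mathcal M_6$ has monodromy group $S_5$. By Lemma 2.2, $\kappa_C$ descends to $\mathcal M_6$ and is symplectic. The last statement follows by taking non zero vectors. ∎

**Definition 5.3.** The *period* of a general $(C,\eta)\in\mathcal R_6$ is the Hodge lattice of type 7
$$
N(C,\eta):=T(C)^{\kappa_C(\eta)}.
$$

We also need to express the tetragonal construction in terms of $B$. This description is known, (cfr. [D2] 2.5). We include a proof of the form which we use.

**Lemma 5.4.** *Let $B\in\mathcal T$ be general and let $\alpha_1,\alpha_2\in J(B)[2]$ be distinct, non zero and orthogonal. Let $(C_i,f_i)$ correspond to $(B,\alpha_i)$. For $j\neq i$ let $\eta_i\in J(C_i)[2]=\alpha_i^\perp/\langle\alpha_i\rangle$ be the class of $\alpha_j$. Then $P(C_1,\eta_1)\cong P(C_2,\eta_2)$.*

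*Proof.* Apply (P4) to $(C_1,\eta_1,f_1)$. The monodromy group is a reflection subgroup of $W(D_4)$ which surjects onto $S_4$. So it is $W(D_4)$ or has type $A_3$. In the second case the double cover would be disconnected. Hence it is $W(D_4)$.

The three covers of degree four are given by three surjections $W(D_4)\to S_4$. Their kernels are distinct. On the other hand they induce the same quotient $S_3$, namely the quotient by the largest normal 2-subgroup. So the three covers have the same trigonal curve $B$, and they correspond to three distinct non zero elements $\alpha_1,\alpha',\alpha''$.

Let $I=\langle\alpha_1,\alpha_2\rangle$. The construction is compatible with the monodromy over $\mathcal T$, which is the full symplectic group by Proposition 5.1. The transvections $t_z$ with $z\in I^\perp$ fix $(\alpha_1,\eta_1)$, so they preserve the set $\{\alpha',\alpha''\}$. But a vector outside $I$ has at least $2^{11}$ images under them. Hence $\{\alpha_1,\alpha',\alpha''\}=I-\{0\}$.

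So one of the three towers is $(C_2,\eta,f_2)$ for some $\eta$. Apply the same argument starting from this tower. It shows that the inverse image of $\langle\eta\rangle$ in $\alpha_2^\perp$ is $I$. Thus $\eta=\eta_2$, and (P4) gives the statement. ∎

## 6. The birationality results

**Theorem 6.1.** *There is a birational map $\Phi:\mathcal A_5\dashrightarrow\mathcal F_7=O(N)\backslash\Omega(N)$ such that*
$$
\Phi(P(C,\eta))=N(C,\eta)
$$
*for a general $(C,\eta)\in\mathcal R_6$. It identifies the Prym map with $s_5$.*

*Proof.* Identify $\mathcal R_6$ with $\mathcal{RF}_5$ by Proposition 5.2, so that $s_5(C,\eta)=N(C,\eta)$. We claim that $P$ is constant on the fibre of $s_5$ at a very general $L'\in\mathcal F_7$.

This fibre is the set of the 27 non zero isotropic vectors of $Q(L')$. By Lemma 3.4 (1) it suffices to compare two incident vectors $u_1,u_2$. Let $L,e_1,e_2$ be as in Lemma 3.4 (2). The corresponding points of $\mathcal{RF}_5$ are
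$$
(L^{e_1},\bar e_2)\quad\text{and}\quad(L^{e_2},\bar e_1).
$$
The correspondences of Proposition 3.6 are finite, so $L$ is very general in $\mathcal F_3$. By Proposition 5.1 we have $L=T(B)$ and $e_i=\kappa_B(\alpha_i)$, where $\alpha_1,\alpha_2$ are distinct, non zero and orthogonal.

Define $(C_i,\eta_i)$ as in Lemma 5.4. Then $T(C_i)=L^{e_i}$. By the definition of $\kappa_{C_i}$ we also have $\kappa_{C_i}(\eta_i)=\bar e_j$ for $j\ne i$. So our two points are $(C_1,\eta_1)$ and $(C_2,\eta_2)$. Their Prym varieties are isomorphic by Lemma 5.4, which proves the claim.

Both $s_5$ and $P$ have degree 27, by Proposition 3.6 and (P2). By Lemma 2.1 we have $P=h\circ s_5$ with $h$ birational. We put $\Phi=h^{-1}$. ∎

Together with Proposition 3.6 this recovers Donagi's theorem that the monodromy group of the Prym map is $W(E_6)$, ([D2] 4.2). Here it appears as the orthogonal group of the discriminant form of $N$.

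**Theorem 6.2.** *$\Phi$ lifts to an $Sp_{10}(\mathbf F_2)$-equivariant birational map*
$$
\mathcal A_5(2)\dashrightarrow\Gamma\backslash\Omega(N).
$$
*Both varieties are of general type.*

*Proof.* Let $A=P(C,\eta)$ and $e=\kappa_C(\eta)$. Over an open subset of $\mathcal R_6$ we have the isomorphism
$$
\kappa_A:\ A[2]=\eta^\perp/\langle\eta\rangle\ \xrightarrow{\ \kappa_C\ }\ e^\perp/\langle e\rangle=V(\Phi(A)).
$$
The local system $V(\Phi(A))$ is full of rank 10 on an open subset of $\mathcal A_5$. The monodromy group of the Prym map has order $51840<|Sp_{10}(\mathbf F_2)|$. By Lemma 2.2, $\kappa_A$ descends to a symplectic isomorphism over an open subset of $\mathcal A_5$.

The two varieties in the statement are the coverings by symplectic bases of these two local systems. This gives the equivariant map. Finally, $\mathcal A_g(2)$ is of general type for $g\ge4$, ([Hk]). ∎

We now turn to divisors. Let $\delta\in N$ satisfy $\delta^2<0$. The *Heegner divisor* $H_\delta$ is the image in $\mathcal F_7$ of a component of $\Omega(\delta^\perp)$. The only vectors of $N$ orthogonal to a very general point of this component are the rational multiples of $\delta$. Hence $H_\delta$ is birational to the quotient of that component by its stabilizer, which is an arithmetic group.

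**Lemma 6.3.** *Let $Z$ be a prime divisor in the moduli space $\overline{\mathcal R}_6$ of stable Prym curves. Assume that its image $Z_1\subset\mathcal A_5'$ by the Prym map and its image $Z_2\subset\mathcal F_7$ by the period map are both divisors. Then $\Phi$ maps $Z_1$ birationally onto $Z_2$.*

*Proof.* Restrict the valuation of $Z$ to the subfield $\mathbf C(\mathcal A_5)=\mathbf C(\mathcal F_7)$. Its centres on the normal varieties $\mathcal A'_5$ and $\mathcal F_7$ are the divisors $Z_1$ and $Z_2$. So its valuation ring is the local ring of each of them, and their function fields coincide. ∎

Let $\mathcal U\subset|-2K_\Sigma|$ be the open set of curves which are smooth or have one node and no other singularity. Their double covers have at most a node. So the period map extends to a morphism $\mathcal U\to\mathcal F_5$. It has finite fibres by the Torelli theorem for K3 surfaces, (see [AK]).

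The map from $\mathcal U$ to the stack of stable curves is étale. Indeed the two have the same dimension, and the kernel of the differential at $C$ is $H^0(T_\Sigma|_C)$. This space vanishes because $H^0(T_\Sigma)=0$ and, by Serre duality, $H^1(T_\Sigma(2K_\Sigma))\cong H^1(T_\Sigma)^*=0$.

Since the maps of Proposition 3.6 are finite, we obtain:

$(*)$ *If a prime divisor of $\overline{\mathcal R}_6$ lies over a divisor of $\overline{\mathcal M}_6$ which meets the image of $\mathcal U$, then its image in $\mathcal F_7$ is a divisor.*

**Theorem 6.4.**

*(1) $\Phi$ maps $\mathcal X_4\subset\mathcal A'_5$ birationally onto $H_r$, where $r^2=-2$ and $(r,N)=\mathbf Z$. One has $r^\perp\cong\langle2\rangle\oplus U\oplus D_4^3\oplus A_1$.*

*(2) $\Phi$ maps the thetanull divisor of $\mathcal A_5$ birationally onto a Heegner divisor $H_\delta$, where $\delta^2=-10$ and $\delta\in2N^*$.*

*Proof.* (1) Let $C\in\mathcal U$ be smooth and close to a general nodal curve $C_0$. Let $\gamma\in J(C)[2]$ be its vanishing cycle, which is non zero. Let $r\in T(C)$ be the vanishing cycle of the K3 surface. Then $r^2=-2$, and the period point of $C_0$ is orthogonal to $r$.

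The local monodromy acts on $J(C)[2]$ as $t_\gamma$, and on $T(C)$ as the reflection in $r$. Since $\kappa_C$ commutes with monodromy, $\kappa_C(\gamma)$ is the class of $r$.

Let $\Delta_0'\subset\overline{\mathcal R}_6$ be the boundary divisor formed by the limits of pairs with $(\eta,\gamma)=0$ and $\eta\ne\gamma$. The Prym map sends it dominantly, with degree 27, to the boundary divisor $\mathcal X_4$, ([FGSV] 7.4).

For such an $\eta$ we have $r\in N(C,\eta)$, and the class of $r$ in $V(N(C,\eta))\cong\eta^\perp/\langle\eta\rangle$ is non zero. Hence $(r,N(C,\eta))=\mathbf Z$. By $(*)$ the image of $\Delta'_0$ in $\mathcal F_7$ is $H_r$, so Lemma 6.3 applies.

By Eichler's criterion, ([GHS] 3.3), $r$ is equivalent under $O(N)$ to a vector of square $-2$ in a summand $U$. This gives $r^\perp$.

(2) The curves with a vanishing thetanull form an irreducible divisor $D\subset\mathcal M_6$, ([T]). Some component $Z$ of its inverse image in $\mathcal R_6$ dominates the thetanull divisor of $\mathcal A_5$, ([LNR]).

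Let $x,y,z$ be general linear forms on $\mathbf P^5$. The curve $C=\Sigma\cap\{y^2=xz\}$ is smooth and belongs to $D$, and the plane $x=y=z=0$ does not meet $\Sigma$. The last property is open, so a general curve of $D$ has this form.

The K3 surface of $C$ has equation $w^2=y^2-xz$, that is,
$$
(y-w)(y+w)=xz .
$$
This defines a morphism from $X$ to a smooth quadric surface. Let $E_1,E_2$ be the pull-backs of the two rulings. Then $E_i^2=0$, and $E_1+E_2=h:=p^*(-K_\Sigma)$ has square 10.

The covering involution exchanges $E_1$ and $E_2$. So $\delta=E_1-E_2$ lies in $T(C)$ and satisfies $\delta^2=-10$. It is orthogonal to the period point, being algebraic. From $\delta=2E_1-h$ we get $\delta\in2T(C)^*\subset2N(C,\eta)^*$. By $(*)$ the image of $Z$ is $H_\delta$, and Lemma 6.3 applies again. ∎

Theorems 6.1, 6.2 and 6.4 prove the theorem of the introduction. We conclude with the three applications announced there.

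**Corollary 6.5.** *There is a congruence subgroup of $O(r^\perp)$ whose modular variety has dimension 14 and Kodaira dimension 10.*

*Proof.* Consider the normalization of $\mathcal A_5'$ in the function field of $\mathcal A_5(2)$. Each of its boundary divisors is fibred over $\mathcal A_4(2)$, and the general fibre is a Kummer fourfold $A/\pm1$, (see [Hk]). This fibre has Kodaira dimension zero and the base is of general type. Kodaira dimension is additive over a base of general type, ([Vi]). So the divisor has Kodaira dimension 10.

By Theorems 6.2 and 6.4, its valuation lies over that of $H_r$. Since $\Gamma\backslash\Omega(N)$ is normal and finite over $\mathcal F_7$, the divisor is birational to a component of the inverse image of $H_r$. Such a component is birational to the quotient of a component of $\Omega(r^\perp)$ by its stabilizer in $\Gamma$. ∎

For a very general $(C,\eta)$ we have $\operatorname{Br}(X)[2]=\operatorname{Hom}(T(C),\mathbf Z/2)$. Let $b_\eta$ be the Brauer class whose kernel is $N(C,\eta)$.

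**Corollary 6.6.** *Outside a countable union of proper closed subvarieties of $\mathcal R_6$, one has $P(C,\eta)\cong P(C',\eta')$ if and only if the twisted K3 surfaces $(X,b_\eta)$ and $(X',b_{\eta'})$ are Fourier–Mukai partners.*

*Proof.* A Fourier–Mukai equivalence induces a Hodge isometry of twisted Mukai lattices, ([HS1]). Conversely, an orientation preserving Hodge isometry is induced by an equivalence, ([HS2]). The transcendental part of the twisted Mukai lattice of $(X,b_\eta)$ is $N(C,\eta)$. So partners have the same Prym variety, by Theorem 6.1.

If the Prym varieties are isomorphic, Theorem 6.1 gives a Hodge isometry $N(C,\eta)\cong N(C',\eta')$. The orthogonal complements in the Mukai lattices are 2-elementary, of signature $(2,5)$ and with $a=7$. By Nikulin's theorems both are isometric to $\langle2\rangle^2\oplus A_1^5$, and every isometry of their discriminant forms lifts. So our isometry extends to the Mukai lattices. If it reverses the orientation, we compose it with the reflection in an algebraic vector of square 2. ∎

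Finally let $\mathcal{RA}_5$ be the moduli space of pairs $(A,\mu)$ with $\mu\in A[2]$ non zero. The theta constants which appear in the Schottky–Jung identities define the *Schottky–Jung map*
$$
\beta:\mathcal{RA}_5\dashrightarrow\mathbf P^{15}/G,\qquad G=Sp_8(\mathbf Z)/\Gamma_4(2,4).
$$
We use Donagi's theta symmetry, ([D3] 3.1). It says that, if $C$ has genus 6 and $\eta_1,\eta_2\in J(C)[2]$ are distinct, non zero and orthogonal, then
$$
\beta(P(C,\eta_1),\bar\eta_2)=\beta(P(C,\eta_2),\bar\eta_1).
$$

**Corollary 6.7.** *$\mathcal{RA}_5$ is birational to $\mathcal{RF}_7$, and $\beta$ factors through $s_7:\mathcal{RF}_7\to\mathcal F_9$.*

*Proof.* The birational map is $(A,\mu)\mapsto(\Phi(A),\kappa_A(\mu))$.

Take two incident vectors in a very general fibre of $s_7$. By Lemma 3.4 (2) they are $(L^{e_1},\bar e_2)$ and $(L^{e_2},\bar e_1)$, with $L$ of type 5. Write $L=T(C)$ and $e_i=\kappa_C(\eta_i)$. By the definitions of $\Phi$ and $\kappa_A$, the two points are $(P(C,\eta_1),\bar\eta_2)$ and $(P(C,\eta_2),\bar\eta_1)$.

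So $\beta$ takes the same value at both. We conclude by Lemmas 3.4 (1) and 2.1. ∎

**Remark 6.8.** The degree of $\beta$ is 119, as announced in [D4] and computed in the preprint [Si]. With this result, Corollary 6.7 shows that $\mathbf P^{15}/G$ is birational to $\mathcal F_9$ and that the monodromy group of $\beta$ is $O_8^-(\mathbf F_2)$. The five $g^1_4$'s of a curve of genus 6, the 27 Prym curves of an abelian fivefold and the 119 points of a fibre of $\beta$ are then the points of the elliptic quadrics in $\mathbf P^3$, $\mathbf P^5$ and $\mathbf P^7$ over $\mathbf F_2$.

## References

[AK] M. Artebani, S. Kondō, *The moduli of curves of genus six and K3 surfaces*, Trans. Amer. Math. Soc. 363 (2011).

[C] H. Clemens, *Double solids*, Adv. Math. 47 (1983).

[D1] R. Donagi, *The unirationality of $\mathcal A_5$*, Ann. of Math. 119 (1984).

[D2] R. Donagi, *The fibers of the Prym map*, Contemp. Math. 136 (1992).

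[D3] R. Donagi, *Non-Jacobians in the Schottky loci*, Ann. of Math. 126 (1987).

[D4] R. Donagi, *The Schottky problem*, Lecture Notes in Math. 1337 (1988).

[DS] R. Donagi, R. Smith, *The structure of the Prym map*, Acta Math. 146 (1981).

[DSS] M. Dittmann, R. Salvati Manni, N. Scheithauer, *Harmonic theta series and the Kodaira dimension of $\mathcal A_6$*, Algebra Number Theory 15 (2021).

[FGSV] G. Farkas, S. Grushevsky, R. Salvati Manni, A. Verra, *Singularities of theta divisors and the geometry of $\mathcal A_5$*, J. Eur. Math. Soc. 16 (2014).

[FV] G. Farkas, A. Verra, *The universal abelian variety over $\mathcal A_5$*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[vG] B. van Geemen, *Some remarks on Brauer groups of K3 surfaces*, Adv. Math. 197 (2005).

[GHS] V. Gritsenko, K. Hulek, G. Sankaran, *Abelianisation of orthogonal groups and the fundamental group of modular varieties*, J. Algebra 322 (2009).

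[H] D. Huybrechts, *Lectures on K3 surfaces*, Cambridge Univ. Press (2016).

[Hk] K. Hulek, *Nef divisors on moduli spaces of abelian varieties*, in Complex analysis and algebraic geometry, de Gruyter (2000).

[HS1] D. Huybrechts, P. Stellari, *Equivalences of twisted K3 surfaces*, Math. Ann. 332 (2005).

[HS2] D. Huybrechts, P. Stellari, *Proof of Căldăraru's conjecture*, Adv. Stud. Pure Math. 45 (2006).

[LNR] M. Lahoz, J. C. Naranjo, A. Rojas, *Geometry of Prym semicanonical pencils and an application to cubic threefolds*, Math. Nachr. 296 (2023).

[M1] D. Mumford, *On the Kodaira dimension of the Siegel modular variety*, Lecture Notes in Math. 997 (1983).

[M2] D. Mumford, *Prym varieties I*, in Contributions to analysis, Academic Press (1974).

[Ma1] S. Ma, *The unirationality of the moduli spaces of 2-elementary K3 surfaces*, Proc. London Math. Soc. 105 (2012).

[Ma2] S. Ma, *Rationality of the moduli spaces of 2-elementary K3 surfaces*, J. Algebraic Geom. 24 (2015).

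[Mk] S. Mukai, *On the moduli space of bundles on K3 surfaces I*, in Vector bundles on algebraic varieties, Tata Institute (1987).

[N] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).

[R] S. Recillas, *Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves*, Bol. Soc. Mat. Mexicana 19 (1974).

[Si] C. Siegel, *The Schottky problem in genus five*, arXiv:1302.5946.

[T] M. Teixidor i Bigas, *The divisor of curves with a vanishing theta-null*, Compositio Math. 66 (1988).

[V] A. Verra, *On the universal principally polarized abelian variety of dimension 4*, arXiv:0711.3890.

[Vi] E. Viehweg, *Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces*, Adv. Stud. Pure Math. 1 (1983).

[W] H. Wang, *The Kodaira dimension and minimal models of $\mathcal A_6$*, arXiv:2610.40136.
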